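\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=1in]{geometry}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Fq}{\mathbb F_q}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\bK}{\mathbb K}
\newcommand{\fg}{\mathfrak g}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cO}{\mathcal O}
\newcommand{\cU}{\mathcal U}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Nilp}{\mathrm{Nilp}}
\newcommand{\LS}{\mathrm{LS}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Or}{\mathrm O}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
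\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title[The monodromy of Hecke eigensheaves]{The monodromy of Hecke eigensheaves\\ and the values of cusp forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a simple adjoint group and let $X$ be a curve of genus at least two. The Hecke eigensheaf of an irreducible local system is generically a local system of known rank $N$ on $\Bun_G(X)$. We determine its monodromy group on the neutral component, for a generic eigenvalue on every curve and for every Zariski dense eigenvalue on a general curve of large genus. This proves a form of Berry's random wave conjecture for unramified cusp forms over function fields with large constant field.
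\end{abstract}

\maketitle

\section{Introduction}
Let $G$ be a simple group of adjoint type, with dual group $\check G$ and fundamental degrees $2=d_1<d_2\le\dots\le d_r$. Fix a smooth projective complex curve $X$ of genus $g\ge2$, and write $\Bun_G^0$ for the neutral component of $\Bun_G$. The geometric Langlands equivalence \cite{GLC1,GLC5} attaches to an irreducible representation $\sigma\colon\pi_1(X)\to\check G$ a Hecke eigensheaf. On a dense open subset of $\Bun_G^0$ it is a local system $V_\sigma$ of rank
\[
N=\prod_{i=1}^r d_i^{(2d_i-1)(g-1)}.
\]
We compute the \emph{monodromy group} $M_\sigma\subset\GL_N$ of $V_\sigma$, meaning the Zariski closure of the image of the fundamental group.

\begin{remark}
The rank was found by Deligne for rank two bundles \cite[Remarque~5.5.2]{Laumon}, and follows from \cite{BD} for opers and from \cite{GLC1} in general. Irreducibility is treated in \cite{FR,GLC1}. The problem of describing $V_\sigma$ concretely is emphasized by Donagi, Pantev and Simpson \cite[\S1.1]{DPS}, who trace it to a question of Sawin and construct $V_\sigma$ by non-abelian Hodge theory when $G=\PGL_2$ and $g=2$. We are not aware of a previous determination of $M_\sigma$ for any simple $G$.
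\end{remark}

\subsection{The monodromy group} The answer depends on the type of $G$ and on the parity of $n:=\dim\Bun_G=(g-1)\dim G$.

\begin{defn}
A closed subgroup $M\subset\GL_N$ is \emph{big} if, up to conjugation,
\[
\begin{cases}
M\supset\SL_N&\text{when some $d_i$ is odd,}\\
M=\Or_N&\text{when every $d_i$ is even and $n$ is even,}\\
M=\Sp_N&\text{when every $d_i$ is even and $n$ is odd.}
\end{cases}
\]
\end{defn}
The first case consists of the types $A_r$ with $r\ge2$, $D_r$ with $r$ odd, and $E_6$.

\begin{thm}\label{thm:generic}
For every $X$ of genus $g\ge2$, the group $M_\sigma$ is big for all $\sigma$ in a dense Zariski open subset of $\Hom(\pi_1(X),\check G)$. This subset contains the very general oper.
\end{thm}
In particular, the generic quantum Hitchin system on $\Bun_G^0$ has big differential Galois group. Local systems of arithmetic origin are far from generic, however, and for them we need the following. Let $\cM_g$ be the moduli stack of curves over $\Z$.

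\begin{thm}\label{thm:dense}
There is an integer $g_0=g_0(G)$, and for each $g\ge g_0$ a nonempty open substack $\cM_g^\circ\subset\cM_g$, such that $M_\sigma$ is big for every $X\in\cM_g^\circ(\C)$ and every $\sigma$ with Zariski dense image.
\end{thm}

\subsection{Relation to the random wave conjecture}
Berry \cite{Berry} predicted that eigenfunctions of chaotic systems have Gaussian value distribution, and Hejhal and Rackner \cite{HR} tested this for Maass forms. For Hecke--Maass forms the third and fourth moments are known \cite{Huang,fourth}, but the distribution is not. Over function fields, Sawin \cite{Sawin} used the characteristic cycles of eigensheaves to bound the largest values of cusp forms. The typical values are governed by monodromy.

Take $G$ split, and let $X$ be a curve over $\Fq$. Call a cuspidal Hecke eigenform $f\colon\Bun_G(\Fq)\to\C$ \emph{of dense type} if its Hecke eigenvalues come from a representation $\pi_1(X)\to\check G(\Ql)$ with Zariski dense image, for some $\ell\nmid q$ and some identification $\Ql\simeq\C$. Let $\mu$ be the probability measure on $\Bun_G^0(\Fq)$ in which the mass of $E$ is proportional to $1/|\Aut(E)|$.

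\begin{thm}\label{thm:waves}
Fix $g\ge g_0$. Let $q$ be large, let $X\in\cM_g^\circ(\Fq)$, and let $f$ be of dense type. One can scale $f$ so that $\int|f|^2d\mu=1$, and choose a maximal compact subgroup $\mathsf K_f$ of a big group, in such a way that for every bounded continuous $\varphi\colon\C\to\C$,
\[
\int\varphi(f)\,d\mu-\int_{\mathsf K_f}\varphi(\tr\gamma)\,d\gamma\longrightarrow0\qquad(q\to\infty),
\]
uniformly in $X$ and $f$.
\end{thm}
Thus $\mathsf K_f$ is the compact orthogonal or symplectic group, or lies between $\mathrm{SU}(N)$ and $\mathrm U(N)$. Each fixed moment of the trace on these groups is Gaussian once $N$ is large \cite{DS}. Hence we obtain the random wave conjecture in the order of limits of Katz and Sarnak \cite{KS}.

\begin{cor}
As $q\to\infty$ and then $g\to\infty$, the value distribution of $f$ tends to the standard Gaussian, uniformly in $X$ and $f$. The Gaussian is real if every $d_i$ is even, and complex otherwise.
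\end{cor}

\begin{remark}
Outside finitely many characteristics, depending on $G$ and $g$, the stack $\cM_g^\circ$ contains a proportion $1-O(1/q)$ of the curves over $\Fq$. We do not prove Theorems~\ref{thm:dense} and~\ref{thm:waves} for the remaining curves or for $g<g_0$, and we do not treat the other components of $\Bun_G$.
\end{remark}

\subsection{Outline of the proof}
We recognize classical groups as Katz does \cite{Katz}: it is enough to find a pseudo-reflection in the monodromy and to show that the identity component acts irreducibly.

After preliminaries in \S\ref{sec:prelim}, we read off a pseudo-reflection from the singular support in \S\ref{sec:reflection}. The everywhere regular nilpotent Higgs fields have multiplicity one in the characteristic cycle, and we show that they are conormal to a \emph{divisor}. In \S\ref{sec:opers} we study a generic oper through its semiclassical limit. Irreducibility on all finite covers becomes the irreducibility of certain covers of a Hitchin fiber, and Theorem~\ref{thm:generic} follows. In \S\ref{sec:mcg} we show that in large genus every Zariski dense $\sigma$ has a Zariski dense mapping class group orbit. In \S\ref{sec:conclusion} we find $V_\sigma$ in the cohomology of a family of varieties which is independent of $\sigma$. This makes bigness constant along orbits on a general curve, and also allows reduction modulo $p$.

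\section{Preliminaries}\label{sec:prelim}

\subsection{Notation} The ground field is $\C$ until \S\ref{sec:conclusion}.
\begin{itemize}
\item $K$ is the canonical bundle of $X$, and $\kappa$ is a square root of $K$. It determines a square root of the canonical bundle of $\Bun_G$, which we use to untwist D-modules.
\item $h\colon T^*\Bun_G^0\to\cA=\bigoplus_iH^0(X,K^{d_i})$ is the Hitchin map, and $\Nilp=h^{-1}(0)$ with its scheme structure. It is Lagrangian. A bundle is \emph{very stable} if it has no nonzero nilpotent Higgs field.
\item $U\subset\Bun_G^0$ is a dense open subscheme consisting of very stable bundles. One exists because a general bundle has no automorphisms \cite{Faltings}. Shrinking $U$ does not change monodromy groups.
\item $R=\Hom(\pi_1(X),\check G)$. This variety is irreducible since $\check G$ is simply connected \cite{Li}. The irreducible representations form a smooth open subset $R^{\mathrm{irr}}$.
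\end{itemize}
A Higgs field is \emph{regular} if its value at every point of $X$ is regular. The map $h$ is smooth at regular Higgs fields: $\fg^{\mathrm{reg}}/G\to\fg/\!/G$ is a gerbe with smooth band, so the obstructions lie in $H^2$ of a vector bundle on $X$.

\subsection{Hecke eigensheaves}
The geometric Langlands equivalence holds in both the de Rham and Betti settings, and is linear over $\operatorname{QCoh}(\LS_{\check G})$ \cite{GLC1,GLC5}. Changing $\kappa$, or the usual conventions, replaces $\sigma$ by a central twist or by its image under an automorphism of $\check G$. This affects none of our statements.

\begin{thm}[{\cite[\S6]{GLC1}}]\label{thm:GR}
For irreducible $\sigma$, the skyscraper sheaf at $\sigma$ corresponds, up to shift, to a regular holonomic Hecke eigensheaf with characteristic cycle $[\Nilp]$. Any eigensheaf with eigenvalue $\sigma$ is the tensor product of this one with a complex of vector spaces. If the centralizer of $\sigma$ is the center of $\check G$, then its restriction $\cF_\sigma$ to $\Bun_G^0$ is simple.
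\end{thm}
So $\cF_\sigma|_U=V_\sigma[n]$. The Verdier dual of an eigensheaf is an eigensheaf for the Chevalley twist of $\sigma$. When every $d_i$ is even the Chevalley involution is inner, and therefore
\begin{equation}\label{eq:selfdual}
V_\sigma^\vee\simeq V_\sigma.
\end{equation}

Let $\cD$ be the sheaf of differential operators on half-forms on $\Bun_G^0$, and let $A$ be the algebra of functions on the space of $\check G$-opers.
\begin{thm}[{\cite[\S\S3, 5]{BD}}]\label{thm:BD}
There is an isomorphism $A\simeq\Gamma(\Bun_G^0,\cD)$, under which $\operatorname{gr}A=h^*\cO(\cA)$. Every oper $\sigma$ is irreducible with central centralizer, and $\cD\otimes_A\C_\sigma$ is the restriction of a Hecke eigensheaf with eigenvalue $\sigma$ and characteristic cycle $[\Nilp]$.
\end{thm}
By Theorem~\ref{thm:GR}, we have $\cF_\sigma\simeq\cD\otimes_A\C_\sigma$ for opers.

\begin{lemma}\label{lem:family}
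There is an algebraic vector bundle on $R^{\mathrm{irr}}$, with an action of $\pi_1(U)$, whose fiber at $\sigma$ is $V_\sigma$.
\end{lemma}
\begin{proof}
Betti sheaves with nilpotent singular support are closed under limits and colimits, and are locally constant on $U$. The stalk at a point of $U$ therefore preserves limits and colimits, and is corepresented by a compact object on which $\pi_1(U)$ acts. The Betti equivalence takes this object to a coherent complex, which is perfect on $R^{\mathrm{irr}}$. The fibers of its dual are the $V_\sigma$, each placed in a single degree. Hence it is a shifted vector bundle.
\end{proof}

\subsection{Linear groups}
A \emph{pseudo-reflection} is an element $T\in\GL_N$ such that $T-1$ has rank one. The following is due to Kazhdan--Margulis, Gabber, and Beukers--Heckman.
\begin{thm}[{\cite[Theorem~1.4]{Katz}}]\label{thm:katz}
A semisimple Lie subalgebra of $\mathfrak{gl}_N$ which acts irreducibly and is normalized by a pseudo-reflection is conjugate to $\mathfrak{sl}_N$, $\mathfrak{so}_N$, or $\mathfrak{sp}_N$.
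\end{thm}
We also use Jordan's theorem: a finite subgroup of $\GL_s(\C)$ has a normal abelian subgroup of index at most a constant $J(s)$. In particular, its irreducible representations have dimension at most $J(s)$.

\section{A pseudo-reflection}\label{sec:reflection}
Everything in this section rests on a computation with rank two bundles.

\begin{lemma}\label{lem:theta}
There is an extension $0\to\kappa^{-1}\to F\to\kappa\to0$ such that
\[
h^0(F\otimes\kappa)=1,\qquad h^0(\Sym^{2m-1}F\otimes\kappa)=0\quad\text{for }2\le m<d_r.
\]
\end{lemma}
\begin{proof}
Such an extension amounts to an $\SL_2$-bundle $F$ with a nowhere vanishing section $u$ of $F\otimes\kappa$. We start from a decomposable $F$ and deform the extension class.

Let $L$ be a general point of the theta divisor $\Theta=\{L:h^0(L\otimes\kappa)>0\}$ in the Jacobian. The spaces $H^0(L^{\pm1}\otimes\kappa)$ are spanned by sections $u_\pm$. Their product $\omega=u_+u_-$ is a general holomorphic differential, so it has simple zeros. Moreover $h^0(L^j\otimes\kappa)=0$ for $2\le|j|\le2d_r$. Otherwise the preimage of $\Theta$ under multiplication by $j$, which is numerically $j^2\Theta$, would contain the $j^{2g}$ distinct translates of $\Theta$ by $j$-torsion points.

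Put $F_0=L\oplus L^{-1}$ and $u=(u_+,u_-)$. The composite $F_0\to\kappa=\kappa^{-1}\otimes K\to F_0\otimes K$ is, up to sign,
\[
\phi=\begin{pmatrix}\omega&-u_+^2\\u_-^2&-\omega\end{pmatrix}.
\]
Choose $\zeta\in H^1(K^{-1})$ with $\langle\zeta,\omega^2\rangle\ne0$. Adding $t\zeta$ to the extension class gives a family $F_t$ with Kodaira--Spencer class $\pm\zeta\phi$.

Fix $1\le m<d_r$. The cohomology of $\Sym^{2m-1}F_0\otimes\kappa$ comes from the two summands $L^{\pm1}\otimes\kappa$. Thus $H^0$ has basis $u_+,u_-$, and by Serre duality $H^1$ has basis $\zeta\omega u_+,\zeta\omega u_-$. In the monomial basis of $\Sym^{2m-1}\C^2$, the standard raising and lowering operators between the weights $\pm1$ are both multiplication by $m$. So cup product with $\zeta\phi$, as a map $H^0\to H^1$, has matrix
\[
\begin{pmatrix}1&-m\\m&-1\end{pmatrix}.
\]
The dimension of its kernel bounds $h^0(\Sym^{2m-1}F_t\otimes\kappa)$ for general $t$. The determinant is $m^2-1$, and the rank is one when $m=1$. Since $F_t\otimes\kappa$ always has the section $u$, a general $F_t$ will do.
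\end{proof}

\begin{prop}\label{prop:reflection}
If $\sigma$ is irreducible with central centralizer, then $M_\sigma$ contains a pseudo-reflection.
\end{prop}
\begin{proof}
Take $F$ as in Lemma~\ref{lem:theta}, with the nilpotent Higgs field $F\to\kappa\to F\otimes K$. The principal homomorphism $\SL_2\to G$ induces a regular nilpotent Higgs bundle $(E,\phi)$ with $E\in\Bun_G^0$. Since $h$ is smooth there, $(E,\phi)$ lies on a unique component of $\Nilp$, and this component has multiplicity one.

By Kostant's theorem, the differential of $\fg\to\fg/\!/G$ at a regular element $x$ has kernel $[\fg,x]$. So the tangent space of $\Nilp\cap T_E^*\Bun_G$ at $\phi$ is $H^0(X,[\fg_E,\phi])$. Put $m_i=d_i-1$. We have $\fg_E=\bigoplus_i\Sym^{2m_i}F$, and the image of $\operatorname{ad}\phi$ consists of the multiples of $u$. Therefore
\[
[\fg_E,\phi]\simeq\bigoplus_{i=1}^r\Sym^{2m_i-1}F\otimes\kappa.
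\]
As $m_1=1$ and $m_i\ge2$ for $i>1$, the tangent space is one-dimensional.

In a smooth chart, our component is the conormal variety of an irreducible closed subset $W$. All its nonempty fibers have dimension at least $\operatorname{codim}W$ at every point, so $\operatorname{codim}W\le1$. Since $\phi\ne0$, the subset $W$ is a divisor. The simple perverse sheaf $\cF_\sigma$ is the intermediate extension of $V_\sigma$. Hence the multiplicity of this conormal variety in its characteristic cycle is the rank of $T-1$, where $T$ is the monodromy around $W$.
\end{proof}

\begin{remark}
For $G=\PGL_2$, the divisor $W$ comes from the theta divisor $h^0(F\otimes\kappa)>0$. It is one of the wobbly divisors of Pal and Pauly \cite{PP}, and gives the trope planes of \cite{DPS} in genus two.
\end{remark}

\section{The generic oper}\label{sec:opers}
Differential Galois groups of quantum integrable systems at a generic eigenvalue were studied by Braverman, Etingof and Gaitsgory \cite{BEG}. We need irreducibility on all finite covers, and obtain it from the classical system.

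\subsection{On the classical side}
\begin{lemma}\label{lem:connected}
For any connected finite \'etale cover $\widetilde U\to U$, the generic fiber of $h\colon T^*\widetilde U\to\cA$ is geometrically integral.
\end{lemma}
\begin{proof}
For very stable $E$ the map $T_E^*\to\cA$ is finite and surjective, so $h$ is flat on $T^*U$. We first claim that the non-regular Higgs fields have codimension at least two in $T^*U$. A general $a\in\cA$ is transverse to the discriminant, and then every Higgs field over $a$ is regular. The $a$ whose discriminant vanishes identically have codimension at least two, as one sees by evaluating at two general points of $X$. For every other $a$, the non-regular locus of $h^{-1}(a)$ has dimension less than $n$ \cite[\S4.16]{Ngo}. (This estimate comes from the product formula and the Kazhdan--Lusztig estimate for affine Springer fibers, which do not depend on the degree of the twisting line bundle.) The claim follows, so $h$ is smooth outside codimension two.

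Let $\cA'$ be the normalization of $\cA$ in the algebraic closure of $\C(\cA)$ inside $\C(T^*\widetilde U)$. Then $h$ factors through $\cA'$, and each cotangent fiber maps finitely onto $\cA'$. If $\cA'\ne\cA$, then $\cA'\to\cA$ ramifies along a divisor, by purity and because $\cA$ is simply connected. The preimage of this divisor contains a divisor of critical points of $h$, a contradiction.
\end{proof}

\subsection{On the quantum side}
Let $k_0\subset\C$ be a countable algebraically closed field over which $X$, $\kappa$ and $U$ are defined. In this subsection we regard $A$ as a $k_0$-algebra. Write $A=k_0[H_1,\dots,H_n]$, where $H_j$ has order $e_j$ and the symbols $h_j$ are coordinates on $\cA$. The list $e_1,\dots,e_n$ contains each $d_i$ exactly $(2d_i-1)(g-1)$ times, so $N=\prod e_j$. Call an oper $\sigma$ \emph{generic} if the numbers $H_j(\sigma)$ are algebraically independent over $k_0$.

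A connected finite \'etale cover $\widetilde U$ of $U$ is defined over $k_0$. Put $\bK=k_0(\widetilde U)$, trivialize the half-forms, and let $D$ be the ring of differential operators of $\bK$. Choose a basis $\partial_1,\dots,\partial_n$ of the derivations, with symbols $p_1,\dots,p_n$. By very stability, $\bK[p]$ is free of rank $N$ over $\bK[h_1,\dots,h_n]$. Lifting a homogeneous basis to operators $P_1,\dots,P_N$ gives a filtered decomposition
\begin{equation}\label{eq:free}
D=\bigoplus_{\alpha=1}^N\bK\cdot P_\alpha\cdot A.
\end{equation}

\begin{prop}\label{prop:wkb}
Let $\sigma$ be a generic oper.
\begin{enumerate}
\item $V_\sigma$ is irreducible on every connected finite \'etale cover $\widetilde U$ of $U$.
\item If some $d_i$ is odd, then $V_\sigma\not\simeq V_\sigma^\vee\otimes\chi$ for every rank one local system $\chi$ on $U$.
\end{enumerate}
\end{prop}
\begin{proof}
Since $\cF_\sigma$ has regular singularities, we may argue with the differential module $V$ over $\C(\widetilde U)$ that it defines.

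Choose $\hbar\in\C$ transcendental over the field generated by $k_0$ and the $H_j(\sigma)$, and put $a_j=\hbar^{e_j}H_j(\sigma)$. Extend the $\hbar$-adic valuation of $k_0(a_1,\dots,a_n)(\hbar)$ to $\C$. The residue field $k$ is algebraically closed, and the residues $\bar a_j$ are algebraically independent over $k_0$. Let $\mathfrak O\subset\C(\widetilde U)$ be the ring of the associated Gauss valuation, that is, the local ring at the generic point of $\widetilde U_k$. It is preserved by the $\partial_i$. Its residue field is $k(\widetilde U)$, and its value group is that of $\C$.

By \eqref{eq:free}, the images of the operators $\hbar^{\operatorname{ord}P_\alpha}P_\alpha$ form a basis of $V$. In this basis $\hbar\partial_i$ acts as $\hbar\partial_i+\Phi_i$, where the matrix $\Phi_i$ has entries in $\mathfrak O$ and reduces to multiplication by $p_i$ on
\[
Q=k(\widetilde U)[p]/(h_1-\bar a_1,\dots,h_n-\bar a_n).
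\]
By Lemma~\ref{lem:connected}, $Q$ is a field. A differential submodule of $V$ meets the lattice $\mathfrak O^N$ in a direct summand of the same rank, whose reduction is an ideal of $Q$. This proves (1).

For (2), suppose $V\simeq V^\vee\otimes\chi$, where $\partial_i$ acts on $\chi$ as $\partial_i+c_i$. Taking determinants gives
\[
N\hbar c_i=2\tr\Phi_i+\hbar\,\partial_iv/v
\]
for some nonzero $v\in\C(\widetilde U)$. Scaling $v$ by a constant, we may assume $v\in\mathfrak O^\times$. The trace of $p_i$ over $\bK[h_1,\dots,h_n]$ is homogeneous of degree one, so it vanishes because every $e_j\ge2$. Thus $\hbar c_i$ lies in the maximal ideal of $\mathfrak O$. Scale the isomorphism by a constant so that it is integral with nonzero reduction. We obtain a nonzero map $Q\to Q^\vee$ which intertwines $p_i$ with minus its transpose. But $h_j$ then acts by $\bar a_j$ on the source and by $(-1)^{e_j}\bar a_j$ on the target. This is impossible if $e_j$ is odd.
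\end{proof}

\begin{prop}\label{prop:sign}
If every $d_i$ is even and $\sigma$ is a generic oper, then the invariant bilinear form on $V_\sigma$ is $(-1)^n$-symmetric.
\end{prop}
\begin{proof}
Take $\widetilde U=U$. Transposition of operators on half-forms preserves $A$ by Theorem~\ref{thm:BD}. It is an involution acting trivially on $\operatorname{gr}A$, so it is the identity on $A$.

As a $D\otimes A$-module, $D$ is resolved by the Koszul complex of the elements $H_j\otimes1-1\otimes H_j$. Dualizing this complex and transposing gives the same complex. On the other hand, for a module which is finite free over $\bK\otimes A$ this operation computes the dual connection. We get an isomorphism of $D$ with $D^\vee=\Hom_{\bK\otimes A}(D,\bK\otimes A)$, that is, a perfect horizontal pairing $\beta$ on $D$ with values in $\bK\otimes A$.

By \eqref{eq:free}, $\operatorname{gr}D^\vee$ is the dual of $\bK[p]$ over $\bK[h_1,\dots,h_n]$. This dual is free over $\bK[p]$ on the residue functional, which has degree $-\delta$ for $\delta=\sum_j(e_j-1)$. So $D^\vee$ is free over $D$ on a functional of degree $-\delta$. The units of $D$ are $\bK^\times$, hence the generator $\beta(1,-)$ is such a functional. It kills the operators of order less than $\delta$, and $\beta(1,P)\in\bK^\times$ for some $P$ of order $\delta$. Now use repeatedly the identity
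\[
\beta(\partial_iP',P'')+\beta(P',\partial_iP'')=\partial_i\beta(P',P'').
\]
It shows first that $\beta(P',P'')=0$ when $\operatorname{ord}P'+\operatorname{ord}P''<\delta$, and then that $\beta(P,1)=(-1)^\delta\beta(1,P)$. The specialization of $\beta$ at $\sigma$ is symmetric or alternating, since $V_\sigma$ is irreducible. Its sign is therefore $(-1)^\delta=(-1)^n$.
\end{proof}

\subsection{Generic eigenvalues}
\begin{proof}[Proof of Theorem~\ref{thm:generic}]
Let $\sigma_0$ be a generic oper. By Proposition~\ref{prop:wkb}(1) the identity component of $M_{\sigma_0}$ acts irreducibly, hence so does its derived Lie algebra. By Proposition~\ref{prop:reflection} and Theorem~\ref{thm:katz}, this Lie algebra is $\mathfrak{sl}_N$, $\mathfrak{so}_N$ or $\mathfrak{sp}_N$. In the last two cases $M_{\sigma_0}$ preserves a form up to scalars, which Proposition~\ref{prop:wkb}(2) excludes if some $d_i$ is odd. If every $d_i$ is even, Proposition~\ref{prop:sign} decides between them. An orthogonal pseudo-reflection has determinant $-1$, so $M_{\sigma_0}$ is big in all cases.

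Let $H$ be $\GL_N$, $\Or_N$ or $\Sp_N$ in the three respective cases. By Lemma~\ref{lem:family}, the $\sigma$ for which $V_\sigma$ is irreducible form an open subset of $R^{\mathrm{irr}}$, which is connected. There $M_\sigma$ is reductive and conjugate into $H$. Indeed, when every $d_i$ is even, \eqref{eq:selfdual} gives a form which is unique up to scalar, and being symmetric or alternating are both closed conditions. In the orthogonal case $\det V_\sigma$ takes values in $\{\pm1\}$, so it is independent of $\sigma$ and nontrivial.

Choose $b\ge1$ so that the $H$-module $\End(\C^N)^{\otimes b}$ has an irreducible summand of dimension greater than $J(N^2)$. The function
\[
\sigma\longmapsto\dim\End_{\pi_1(U)}\big(\End(V_\sigma)^{\otimes b}\big)
\]
is upper semicontinuous. It is bounded below by the corresponding dimension for $H$, with equality at $\sigma_0$. On the open set where equality holds, every irreducible $H$-summand stays irreducible under $M_\sigma$. By Jordan's theorem, the image of $M_\sigma$ in $\PGL_N$ is infinite. Its Lie algebra is a nonzero submodule of the summand $\operatorname{Lie}[H,H]$, and so equals it. Thus $M_\sigma$ is big.
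\end{proof}

\section{Mapping class group orbits}\label{sec:mcg}
Let $\Sigma$ be a closed oriented surface of genus $g$, let $\pi=\pi_1(\Sigma)$, and let $\Aut^+(\pi)$ be the group of orientation-preserving automorphisms. This section is purely topological.

\begin{prop}\label{prop:orbit}
There is $g_0=g_0(G)\ge2$ such that, for $g\ge g_0$, every $\sigma\in R$ with Zariski dense image has a Zariski dense $\Aut^+(\pi)$-orbit.
\end{prop}
See Gelander \cite[\S4]{Gelander} for the analogous question for free groups. We follow Goldman and Xia \cite{GX} in passing from Dehn twists to Hamiltonian flows. This reduces the proposition to a statement about simple curves and the tangent group $T\check G=\check G\ltimes\check\fg$. Below, ``dense'' means Zariski dense.

\subsection{Simple closed curves}
\begin{lemma}\label{lem:simple}
Let $\rho\colon\pi\to T\check G$ have dense image. If $g$ is large in terms of $G$, then the elements $\rho(\gamma)$, for $\gamma$ freely homotopic to a nonseparating simple closed curve, are dense in $T\check G$.
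\end{lemma}
\begin{proof}
Let $\bar\rho$ be the projection of $\rho$ to $\check G$. Fix an embedding $\check G\subset\GL_s$ and put $J=J(s)$.

A \emph{piece} is a compact connected subsurface $P\subset\Sigma$ of positive genus with one boundary circle, on which we put a base point. Let $\Lambda(P)\subset\pi_1(P)$ consist of the nonseparating simple loops which leave the base point to the left of where they return. This set generates $\pi_1(P)$ and is preserved by the mapping class group of $P$. Let $S(P)$ be the closure of $\rho(\Lambda(P))$, which is well defined up to conjugation. If disjoint pieces $P,P'$ are joined by a band along an arc $c$, the result is a piece $P''$, and concatenation of loops gives
\begin{equation}\label{eq:join}
\Lambda(P'')\supset\Lambda(P)\cdot c\,\Lambda(P')\,c^{-1}.
\end{equation}
Call an irreducible closed subset of $T\check G$ \emph{admissible} if its image in $\check G$ is infinite. Let $d(P)$ be the largest dimension of an admissible subset of $S(P)$, or zero if there is none. We will find a piece with $S(P)=T\check G$.

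\smallskip
\emph{Step 1. There is $b=b(G)$ such that, after discarding at most $b$ members of any collection of disjoint pieces, there is a piece $P_0$ of genus at most $b$, disjoint from the rest, with $\rho(\pi_1(P_0))$ dense.}

Fix an irreducible representation $W$ of $\check G$ of dimension greater than $J$. From any generating set of $\pi$, we can select at most $(\dim\check\fg)^2+(\dim W)^2$ elements whose images generate the algebras $\End(\check\fg)$ and $\End(W)$. They generate an infinite subgroup of $\check G$ acting irreducibly on $\check\fg$, which is therefore dense. The closure of the subgroup they generate in $T\check G$ meets $\check\fg$ in $0$ or $\check\fg$. In the first case, one more generator outside this closure gives a dense subgroup. So a bounded number $b$ of generators suffices.

Now choose $g$ disjoint one-holed tori in $\Sigma$, each inside one of the given pieces or disjoint from all of them. Join them to a base point by disjoint arcs, each of which enters only the piece containing its torus, if there is one. These tori generate $\pi$, so at most $b$ of them have dense image. Take for $P_0$ a neighborhood of those tori and their arcs.

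\smallskip
\emph{Step 2. For any $k$, if $g$ is large in terms of $k$ and $G$, there are $k$ disjoint pieces with $d(P)\ge1$.}

By Step 1 we can find $P_0$ and $2k$ further disjoint pieces of genus $\max(s^2,sJ^2)$. We may assume that $k$ of the latter have $d(P)=0$. For such a piece $\bar\rho(\Lambda(P))$ is finite, so $\bar\rho|_{\pi_1(P)}$ has a finite mapping class group orbit. Landesman and Litt \cite[Theorem~1.2.1]{LL} prove that a representation of a punctured surface group of genus $m$, with finite orbit and rank less than $\sqrt{m+1}$, has finite image. So $\bar\rho(\pi_1(P))$ is finite. Let $B$ be a normal abelian subgroup of index at most $J$.

We claim that $P$ contains a nonseparating simple curve killed by $\bar\rho$. We use a pigeonhole argument as in \cite[\S6]{DT}. Given $J$ disjoint one-holed tori $T_i\subset P$, joined to the base point in order, and loops $x_i\in\Lambda(T_i)$, some product $x_ix_{i+1}\cdots x_j$ maps into $B$. It is simple and nonseparating by \eqref{eq:join}. Hence a subpiece of genus $J^2$ contains $J$ disjoint one-holed tori $T_i$, each with a nonseparating curve $\alpha_i$ mapping into $B$. Repeat the argument with $x_i$ crossing $\alpha_i$ once. We get two curves which meet once and map into $B$, and thus a one-holed torus mapping into $B$. Joining $s$ such tori gives a subpiece of genus $s$ mapping into $B$. The image of its homology $\Z^{2s}$ is a finite abelian subgroup of $\GL_s$, so it has $s$ generators. The kernel therefore contains a primitive vector, and a simple curve representing that vector proves the claim.

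We now have $k$ disjoint one-holed tori, away from $P_0$, with standard generators $\alpha_i,\beta_i$ and $\bar\rho(\beta_i)=1$. Cut $\Sigma$ along each $\beta_i$, drag one of the two resulting circles around a loop $w_i\in\pi_1(P_0)$, and reglue. This homeomorphism sends $\alpha_i$ to $w_i\alpha_i$ modulo the normal closure of the $\beta_j$. By Selberg's lemma the torsion of $\bar\rho(\pi)$ has bounded exponent, so by density we can choose $w_i$ with $\bar\rho(w_i\alpha_i)$ of infinite order. The images of the $k$ tori are disjoint. Each has $d\ge1$, as one sees by applying Dehn twists along the image of $\alpha_i$ to the image of $\beta_i$.

\smallskip
\emph{Step 3. Suppose no piece has $S(P)=T\check G$. If there are $2k+b$ disjoint pieces with $d(P)\ge d\ge1$, then there are at least $k/(2b+1)$ disjoint pieces with $d(P)\ge d+1$.}

Apply Step 1, and name $2k$ of the remaining pieces $P_1,\dots,P_k,P_k',\dots,P_1'$. Join them, in this order, to a short interval of $\partial P_0$ by disjoint arcs. Choose admissible subsets $C_i\subset S(P_i)$ and $C_i'\subset S(P_i')$ of dimension $d$. Let $c$ run through the trivial loop and at most $2b$ elements of $\Lambda(P_0)$ generating $\pi_1(P_0)$. For each $c$, joining $P_i$ to $P_i'$ along $k$ parallel copies of $c$ gives $k$ disjoint pieces. By \eqref{eq:join}, the $i$th has $d(P)\ge\dim\overline{C_i\rho(c)C_i'}$. It is enough to show that for each $i$ some $c$ makes this dimension exceed $d$, since one $c$ then works for $k/(2b+1)$ values of $i$.

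Suppose the dimension is $d$ for all $c$. Then $C_i\rho(c)y$ is independent of $y\in C_i'$. Fix such a $y$. The right stabilizer $H$ of $C_i$ contains $\rho(c)C_i'y^{-1}\rho(c)^{-1}$. Comparing dimensions, $C_i$ is a coset of $H$ and
\[
\rho(c)^{-1}H\rho(c)=C_i'y^{-1}.
\]
The right side is independent of $c$, so $H$ is normal in $T\check G$. Its image in $\check G$ is infinite, hence is all of $\check G$, and taking commutators gives $H\supset\check\fg$. Thus $C_i=T\check G$, contrary to assumption.

\smallskip
Since $d(P)\le\dim T\check G$, Steps 2 and 3 prove the lemma.
\end{proof}

\subsection{Twist flows}
\begin{proof}[Proof of Proposition~\ref{prop:orbit}]
The orbit closure is stable under conjugation by $\check G$, because $\sigma$ has dense image. Its singular locus is closed and invariant, so it does not contain $\sigma$. Let $Y$ be the component through $\sigma$. A finite index subgroup of the mapping class group preserves $Y$, and has finitely many orbits on oriented nonseparating simple closed curves. Call such a curve $\gamma$ \emph{good} if the map $Y\to\check G$, $\tau\mapsto\tau(\gamma)$, is dominant. Then a single proper closed subset $C\subset\check G$ contains $\sigma(\gamma)$ for all $\gamma$ which are not good.

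Fix a nonconstant invariant function $\psi$ on $\check G$, and put $\psi_\gamma(\tau)=\psi(\tau(\gamma))$. Near $\sigma$ the character variety is smooth and symplectic. By Goldman \cite{Goldman}, the Hamiltonian vector field of $\psi_\gamma$ is an infinitesimal twist along $\gamma$ by an element of $\check\fg$ centralizing $\tau(\gamma)$. Suppose $\gamma$ is good and $\tau\in Y$ is very general. Then every nonzero power of $\tau(\gamma)$ generates a dense subgroup of its centralizer, a maximal torus. A power of the Dehn twist along $\gamma$ preserves $Y$, so $Y$ contains all twists of $\tau$ by this torus. The Hamiltonian vector field is therefore tangent to the image of $Y$ at $\tau$, and by continuity at $\sigma$.

If $Y\ne R$, there is a nonzero class $\xi\in H^1(\pi,\check\fg_\sigma)$ symplectically orthogonal to the image of $Y$. Then $d\psi_\gamma(\xi)=0$ for every good $\gamma$. A cocycle representing $\xi$ lifts $\sigma$ to $\rho\colon\pi\to T\check G$. The image of $\rho$ is dense, for otherwise its closure is a conjugate of $\check G$ and $\xi=0$. But for every nonseparating simple $\gamma$, the element $\rho(\gamma)$ lies over $C$ or in the hypersurface $d\psi=0$. This contradicts Lemma~\ref{lem:simple}.
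\end{proof}

\section{Concluding the proof}\label{sec:conclusion}

\subsection{A uniform construction of eigensheaves}
We use the averaging functors of Frenkel, Gaitsgory and Vilonen \cite{FGV}. The idea that a high enough averaging functor isolates an eigensheaf for general $G$ is due to Lysenko \cite[\S2.8]{Lysenko}.

Let $\sigma$ have dense image. Let $[\sigma]$ be the set of isomorphism classes of $\check G$-local systems $\tau$ such that $\check\fg_\tau\simeq\check\fg_\sigma$ as local systems of vector spaces. Such an isomorphism normalizes the adjoint group of $\check G$. So $[\sigma]$ is the orbit of $\sigma$ under the finite group
\[
\Delta=\Hom(\pi_1(X),Z(\check G))\rtimes\operatorname{Out}(\check G).
\]
Let $\mathcal K$ be the perfect complex on $\LS_{\check G}$ whose fiber at $\tau$ is $R\Gamma(X,\check\fg_\tau\otimes\check\fg_\sigma)$. Fix a very stable $E_0\in\Bun_G^0$, let $\delta_{E_0}$ be the $!$-pushforward of $\C$ from this point, and set
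\[
\nu=(2g-2)(\dim G)^2+1,\qquad\cG_\sigma=\Sym^\nu(\mathcal K)\star\delta_{E_0},
\]
where $\star$ is the spectral action.

The spectral action is given by Hecke functors, so $\cG_\sigma$ is explicit. Let $\cH\to X^\nu$ be the Schubert variety of modifications of $E_0$ at $\nu$ moving points which supports the Satake sheaf $\mathcal S$ of $\check\fg^{\boxtimes\nu}$. Let $e\colon\cH\to\Bun_G^0$ record the modified bundle. Up to shift, $\cG_\sigma$ is the summand of
\begin{equation}\label{eq:average}
e_!\big(\mathcal S\otimes\check\fg_\sigma^{\boxtimes\nu}\big)
\end{equation}
cut out by the symmetric group. The cohomology sheaves of $\mathcal S$ are constant along the Schubert strata.

\begin{lemma}\label{lem:average}
The irreducible constituents of the cohomology sheaves of $\cG_\sigma|_U$ are exactly the $V_\tau$ for $\tau\in[\sigma]$.
\end{lemma}
\begin{proof}
If $\tau\notin[\sigma]$, the fiber of $\mathcal K$ at $\tau$ is a vector space of dimension $\nu-1$ in degree one, so its $\nu$th symmetric power vanishes. If $\tau\in[\sigma]$, the fiber has nonzero $H^0$, so its symmetric powers do not vanish. The compact D-module $\delta_{E_0}$ corresponds to a coherent complex. Its support contains $[\sigma]$, because $\cF_\tau$ has nonzero fiber at $E_0$. Thus $\cG_\sigma$ corresponds to a coherent complex with support exactly $[\sigma]$. As $\cG_\sigma$ lives on $\Bun_G^0$, it is a direct sum over $\tau\in[\sigma]$ of nonzero finite extensions of shifts of the simple perverse sheaves $\cF_\tau$.
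\end{proof}

\subsection{Varying the curve}\label{subsec:vary}
The stack of pairs $(X,E_0)$, with $E_0\in\Bun_G^0(X)$, is smooth over $\cM_g$ with geometrically connected fibers. Choose a smooth morphism to this stack, with geometrically irreducible generic fiber, from an integral scheme $S$ of finite type over $\Z$. Let $\mathcal X\to S$ be the resulting curve, and let $\cU\subset\Bun_G^0(\mathcal X/S)$ be a dense open subscheme. By resolution of singularities in characteristic zero and spreading out, we may shrink $\cU$ and then $S$ so that the following hold.
\begin{enumerate}
\item[(a)] In characteristic zero, $E_0$ and the points of $\cU$ are very stable.
\item[(b)] $\cU$ is the complement of a relative simple normal crossings divisor in a smooth proper $S$-scheme with geometrically connected fibers.
\item[(c)] $\cH|_{\cU}$ has a finite stratification refining the Schubert stratification. Each stratum $e_\alpha\colon\cH_\alpha\to\cU$ is the complement of a relative simple normal crossings divisor in a smooth proper $\cU$-scheme, to which the map to $\mathcal X^\nu$ extends.
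\end{enumerate}
We also invert on $S$ the finitely many primes excluded in \cite{GRp}. \emph{None of these choices involves $\sigma$.} Define $\cM_g^\circ$ to be the image of $S$.

By (c) and smooth proper base change, the sheaves $R^ie_{\alpha!}(\mathcal E^{\boxtimes\nu})$ are local systems whenever $\mathcal E$ is a local system on $\mathcal X$. The same holds after any base change of $S$, in the analytic or the $\ell$-adic setting.

\begin{proof}[Proof of Theorem~\ref{thm:dense}]
Let $s\in S(\C)$ lie over $X$. Over a small ball around $s$, the local system $\sigma$ extends to $\mathcal X$. By (c), the complex \eqref{eq:average} for this family has locally constant cohomology on $\cU$, and so does its summand $\cG_\sigma$. By (b), $\cU(\C)\to S(\C)$ is a fiber bundle. Lemma~\ref{lem:average} now shows that the collection of groups $\{M_\tau\}_{\tau\in[\sigma]}$ is unchanged when $\sigma$ is transported along a path in $S(\C)$.

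The map $S_\C\to\cM_{g,\C}$ is dominant with geometrically irreducible generic fiber, so $\pi_1(S(\C),s)$ surjects onto the mapping class group. Our collection thus depends only on the orbit of $\sigma$. Let $\Omega\subset R$ be the open set of Theorem~\ref{thm:generic}. By Proposition~\ref{prop:orbit}, the orbit meets the intersection of the finitely many $\Delta$-translates of $\Omega$. At such a point every member of the collection is big.
\end{proof}

\subsection{Reduction modulo $p$}
From now on $g\ge g_0$, $X\in\cM_g^\circ(\Fq)$, and $k=\overline{\mathbb F}_q$. Let $\sigma\colon\pi_1(X)\to\check G(\Ql)$ have dense image. The geometric fundamental group also has dense image, since $\check G$ has no nontrivial abelian quotient. Choose $s\in S(k)$ over $X$ and lift it to the Witt vectors $W(k)$. Let $\bar\eta\simeq\operatorname{Spec}\C$ be the geometric generic point.

We use the following results of Gaitsgory and Raskin \cite{GRp}.
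\begin{enumerate}
\item[(i)] Over $\bar\eta$, the $\ell$-adic Langlands functor is an equivalence compatible with the Betti one. Over $k$, it is an equivalence onto the part of the spectral category supported on a union ${}'\LS$ of components of the stack of local systems with restricted variation.
\item[(ii)] The nearby cycles functor from $\bar\eta$ to $k$ is t-exact and commutes with Hecke functors. It is an equivalence on the summands indexed by components of ${}'\LS$.
\item[(iii)] Compact objects with nilpotent singular support are compact among all sheaves. In particular, they are extended by zero from quasi-compact open substacks.
\item[(iv)] The space of finitely supported functions on $\Bun_G(\Fq)$ is Hecke-equivariantly isomorphic to the space of sections of the dualizing sheaf on the Frobenius fixed locus of ${}'\LS$.
\end{enumerate}

\begin{prop}\label{prop:modp}
Over $k$ there is a Hecke eigensheaf with eigenvalue $\sigma$ whose restriction $\cF_\sigma$ to $\Bun_G^0$ is simple and perverse. On $\cU_s$ it is a shift of a local system $V_\sigma$ of rank $N$ with big monodromy, which is a constituent of some $R^ie_{\alpha!}(\check\fg_\sigma^{\boxtimes\nu})$.
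\end{prop}
\begin{proof}
The local system $\sigma$ extends to $\mathcal X_{W(k)}$, and has dense image over $\bar\eta$. By Theorem~\ref{thm:dense} and Lemma~\ref{lem:average}, the local system $V_{\sigma,\bar\eta}$ has big monodromy and is a constituent of the generic fiber of some $R^ie_{\alpha!}(\check\fg_\sigma^{\boxtimes\nu})$. The latter sheaf is lisse on $\cU_{W(k)}$. By (b), Abhyankar's lemma and tame specialization \cite[Expos\'e~XIII]{SGA1}, both maps
\[
\pi_1(\cU_{\bar\eta})\longrightarrow\pi_1(\cU_{W(k)})\longleftarrow\pi_1(\cU_s)
\]
are surjective. So $V_{\sigma,\bar\eta}$ extends to $\cU_{W(k)}$, and its special fiber has the same monodromy group. Up to shift, this special fiber is the restriction to $\cU_s$ of the nearby cycles of the eigensheaf. In particular the nearby cycles are nonzero, so $\sigma\in{}'\LS$, and (ii) gives the rest.
\end{proof}

\begin{remark}
The preprint \cite{OpenAI} proves, under hypotheses on the characteristic, that ${}'\LS$ contains every component. We do not use this.
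\end{remark}

\subsection{The values of cusp forms}
\begin{proof}[Proof of Theorem~\ref{thm:waves}]
Let $\sigma$ be the parameter of $f$, and identify $\Ql$ with $\C$. Implied constants depend only on $G$ and $g$ unless indicated.

By (i), the eigensheaf of Proposition~\ref{prop:modp} is isomorphic to its Frobenius pullback as an eigensheaf, so it has a Weil structure. The normalizer of the geometric monodromy group $M=M_\sigma$ in $\GL_N$ is $\mathbb G_m\cdot M$. After scaling the Weil structure, we may therefore assume that the arithmetic monodromy group is also $M$. Then $\det V_\sigma$ has finite order \cite[1.3.4]{Deligne}, so $V_\sigma$ is pure of weight zero \cite[\S VII]{LLafforgue}, and its intermediate extension $\cF_\sigma$ is pure. Let $\mathsf K_f$ be a maximal compact subgroup of $M$.

Let $t$ be $(-1)^n$ times the trace function of the eigensheaf. It is a Hecke eigenfunction with the same eigenvalues as $f$. It is finitely supported by (iii), hence cuspidal \cite[\S8]{VLafforgue}. We claim that such eigenfunctions form a space of dimension one. Indeed, let $\sigma'$ be a semisimple parameter with the same Hecke eigenvalues. By Chebotarev's theorem, the closure of the image of $(\sigma,\sigma')$ is the graph of an automorphism of $\check G$ fixing all characters, so $\sigma'$ is conjugate to $\sigma$. Moreover $R\Gamma(X_k,\check\fg_\sigma)$ is concentrated in degree one and pure of weight one, so $\sigma$ is an isolated smooth point of the Frobenius fixed locus. The claim now follows from (iv). Thus $f$ is a multiple of $t$, provided $t\ne0$.

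By Harder \cite{Harder}, cusp forms on $\Bun_G^0$ are supported on an open substack $\mathcal B$ given by a bound on the Harder--Narasimhan type which depends only on $G$ and $g$. The mass formula gives $\mu(\mathcal B(\Fq))=1+O(q^{-1/2})$. Adding level structure, write $\mathcal B$ as the quotient of a smooth, geometrically connected, quasi-projective variety $Z$ by a connected linear group. By Lang's theorem, counting measure on $Z(\Fq)$ pushes forward to a multiple of $\mu|_{\mathcal B}$.

We now use quantitative sheaf theory \cite[\S\S6--7]{QST}. It assigns to a complex on a quasi-projective variety a complexity, which controls its Betti numbers. For varieties and maps of bounded degree, bounded complexity is preserved by the six operations, by passage to perverse constituents, and by intermediate extension. Here $X$, $Z$, $\cU_s$, the strata $\cH_\alpha$ and the maps between them belong to families of finite type over $\Z$, so they have bounded degree. The sheaf $\check\fg_\sigma$ is lisse of bounded rank on a projective curve, so it has bounded complexity. By the last assertion of Proposition~\ref{prop:modp}, so does the pullback of $\cF_\sigma$ to $Z$. The quasi-orthogonality theorem for pure simple perverse sheaves \cite[\S7]{QST} then gives
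\begin{equation}\label{eq:norm}
\int|t|^2\,d\mu=1+O(q^{-1/2}).
\end{equation}

Let $Z^\circ\subset Z$ be the largest open subset on which $\cF_\sigma$ is lisse. It is defined over $\Fq$. By purity of the branch locus, its complement is a union of divisorial components of the complement of the preimage of $\cU_s$. So this complement has bounded degree, and contains a proportion $O(1/q)$ of the points. On $Z^\circ$, the sheaf $V_\sigma^{\otimes a}\otimes(V_\sigma^\vee)^{\otimes b}$ has Betti numbers bounded in terms of $a$, $b$, $G$ and $g$. Frobenius acts trivially on its geometric coinvariants. The trace formula and Deligne's theorem \cite{Deligne} yield
\begin{equation}\label{eq:moments}
\frac1{|Z^\circ(\Fq)|}\sum_{z\in Z^\circ(\Fq)}t(z)^a\,\overline{t(z)}^{\,b}=\int_{\mathsf K_f}(\tr\gamma)^a\,(\overline{\tr\gamma})^b\,d\gamma+O_{a,b}(q^{-1/2}).
\end{equation}

By \eqref{eq:norm}, for large $q$ we have $t\ne0$, and we may normalize $f=ct$ with $c>0$ and $c=1+O(q^{-1/2})$. Both $t$ on $Z^\circ(\Fq)$ and the trace on $\mathsf K_f$ take values in the disc of radius $N$. Approximating $\varphi$ on the disc of radius $2N$ by polynomials in $z$ and $\bar z$, we deduce the theorem from \eqref{eq:moments}.
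\end{proof}

\end{document}
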